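# The eigenvalue problem at the bit cost of matrix multiplication, deterministically

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a Schur form and a diagonalization of any complex $n\times n$ matrix, with backward error $2^{-b}$, in $n^{\omega+o(1)}\,b\,(\log b)^{O(1)}$ bit operations. Up to the subpolynomial factors, this is the cost of multiplying two matrices with $b$-bit entries. Earlier algorithms for general matrices in nearly matrix multiplication time were randomized and superlinear in $b$. The best deterministic algorithm was cubic and assumed exact arithmetic.

## 1. Introduction

Fix any constant $\omega$ larger than the exponent of matrix multiplication. Norms are spectral norms, and $\tilde O$ hides polylogarithmic factors in the dimension and the number of bits. Two $n\times n$ matrices with $b$-bit entries can be multiplied in $\tilde O(n^\omega b)$ bit operations.

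Banks, Garza-Vargas, Kulkarni and Srivastava [1] gave a randomized algorithm that diagonalizes any matrix in nearly matrix multiplication time. They asked for a deterministic algorithm and for a better dependence on the accuracy [1, §6]; see also [2, §3]. The best results we know for backward error $2^{-b}$ are the following.

| Work | Output | Deterministic | Cost |
|---|---|---|---|
| Banks et al. [1] | diagonalization | no | $\tilde O(n^\omega b^6)$ bit operations |
| Colbrook [3] | Schur form | no | $\tilde O(n^3b^3)$ bit operations |
| Colbrook [4] | diagonalization | yes | $\tilde O(n^3b^{O(1)})$ exact real operations |
| Pan–Chen [5] | eigenvalues | yes | $\tilde O(n^{\omega+1}b)$ bit operations |

For Hermitian matrices, Shah [6] gave a randomized algorithm in nearly matrix multiplication time with nearly optimal precision. Sobczyk [7] gave deterministic ones, in finite precision for eigenvalues and in exact arithmetic for eigenvectors.

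**Theorem 1.** There is a deterministic algorithm that, given $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$ and an integer $b\ge2$, uses
$$n^{\omega+o(1)}\,b\,(\log b)^{O(1)}$$
bit operations and returns the following matrices with dyadic entries.

(a) A matrix $\tilde U$ and an upper triangular $T$ with $\|A-\tilde UT\tilde U^*\|\le2^{-b}$ and $\|\tilde U^*\tilde U-I\|\le2^{-b}$.

(b) An invertible $V$ and a diagonal $\Lambda$ with $\|A-V\Lambda V^{-1}\|\le2^{-b}$ and $\log(\|V\|\|V^{-1}\|)\le n^{o(1)}b(\log b)^{O(1)}$.

No assumption is made on eigenvalue gaps or conditioning. To our knowledge the running time is new even for randomized algorithms. It is optimal relative to matrix multiplication, up to the subpolynomial factors (§8).

Two limitations should be noted. The bound on the condition number of $V$ is weaker than the polynomial bounds of [1, 4], which we recover only with randomness (§8). Also, the algorithm uses variable precision rather than one floating-point format.

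**Method.** We start from the progressive-precision multigrid of Tamstorf, Benzaken and McCormick [8]. They give the quantization of the matrix its own error budget, let the precision depend on the level, and use iterative refinement so that the inner solver needs very few bits.

Here we spend the quantization budget on prescribing the last bit of every entry. A one-bit inner solver then suffices on every level of a Krylov hierarchy, and we obtain the exact characteristic polynomial of the quantized matrix (§3). The hierarchy and its lifting scheme are Villard's [9], with the prime 2 replacing his homotopy variable, as in Dixon's $p$-adic lifting [10].

Eigenvalues alone do not give invariant subspaces, so we need two more ingredients. Section 5 finds a small perturbation that bounds the resolvent at many points of a circle. Section 6 uses the eigenvalues to find a balanced splitting circle after trying only polylogarithmically many circles, although each try perturbs the spectrum. The outer recursion is spectral divide and conquer, as in [1]. Splitting circles come from polynomial root-finding [11].

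## 2. Conventions and cited tools

We use four known deterministic results. In them $p\ge\log n$.

* **(F1)** [11] The roots of a monic polynomial of degree $n$, all of modulus $O(1)$, can be approximated within $2^{-p}$, with multiplicities, in $\tilde O(n^2p)$ bit operations.
* **(F2)** [12] If $\|M\|,\|M^{-1}\|\le2^p$, then $M^{-1}$ can be computed within $2^{-p}$ in $\tilde O(n^\omega p)$ bit operations.
* **(F3)** (Schönhage's reduction, analysed in [7].) For Hermitian $H$ of norm $O(1)$, one can compute a Hermitian tridiagonal $T$ and a matrix $\tilde U$ with $\|\tilde U^*\tilde U-I\|,\|H-\tilde UT\tilde U^*\|\le2^{-p}$ in $\tilde O(n^\omega p)$ bit operations.
* **(F4)** [13] In time $\mathrm{poly}(m/\varepsilon)$ one can construct a multiset of $O((m/\varepsilon)^2)$ vectors $v\in\mathbb F_2^m$ such that $|\mathbb E_v(-1)^{u\cdot v}|\le\varepsilon$ for all $u\ne0$.

Put $\bar p=(nb)^{C_0}$, where $C_0$ is a large constant, and let $N$ be the least power of two with $N\ge(n\bar p)^4$. These values stay fixed when we recurse on smaller matrices. All precisions $p$ in §§4–6 lie between $\log_2(8nN)$ and $O(\bar p)$; this is checked in §7.

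A quantity is *small* if it is at most $2^{O(\sqrt q\log(2q))}(\log b)^{O(1)}$, where $q=\max(1,\lceil\log_2n\rceil)$. In particular $\log N$ is small.

Write $\nu_\tau(M)$ for the number of eigenvalues of $MM^*$ below $\tau^2$. The *grid* on the circle with centre $c$ and radius $\rho$ is
$$\Omega(c,\rho)=\{c+\rho\zeta:\zeta^N=1\}.$$
All centres and radii are $O(1)$.

Some intermediate quantities involve square roots, exponentials or roots of unity. We evaluate them to $O(p)$ bits, where $2^{-p}$ is the smallest tolerance in use. This suffices because they enter only expressions with Lipschitz constant $2^{O(p)}$, and all our comparisons have error margins.

## 3. Eigenvalues by designed quantization

**Proposition 2.** Given $A$ of norm $O(1)$ and $p\ge\log n$, one can compute in $\tilde O(n^\omega p)$ bit operations a matrix $\check A$ with $\|A-\check A\|\le2^{-p}$, its exact characteristic polynomial, and all its eigenvalues within $2^{-p}$.

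*Proof.* Index coordinates from 0, and let $S$ be the nilpotent shift $e_i\mapsto e_{i+1}$. Put $p'=p+\lceil\log_2n\rceil+1$. Round $2^{p'}A$, with entrywise error at most $2$, to a Gaussian-integer matrix $B$ satisfying
$$B\equiv S\pmod2.$$
Set $\check A=2^{-p'}B$. We may assume that $n$ is a power of two: placing $B$ in the leading block of a larger shift only multiplies the characteristic polynomial by a power of $x$. Choose $\beta=O(p)$ with $1+\|B\|\le2^\beta$.

For $d=1,2,4,\dots,n$, put $m=n/d$ and
$$Y=[e_0,e_d,e_{2d},\dots],\qquad X=[e_{d-1},e_{2d-1},\dots],\qquad H_k=X^TB^kY.$$
Level $d$ stores the $m\times m$ matrices $H_0,\dots,H_{2d-1}$ exactly. Level 1 stores $I$ and $B$. At level $d$ we work modulo $2^P$, where $P$ is the least power of two that is at least $4d\beta+2$.

The matrix $[Y,BY,\dots,B^{d-1}Y]$ is a permutation matrix modulo 2, so it is invertible modulo $2^P$. Thus $B^dY\equiv\sum_{j<d}B^jYF_j$ for some $F_j$, and
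$$H_{k+d}\equiv\sum_{j<d}H_{k+j}F_j\pmod{2^P}\qquad(k\ge0).\tag{1}$$
The equations with $k<d$ form a system $\mathcal HF\equiv R$, where $\mathcal H=(H_{k+j})_{k,j<d}$. Modulo 2, we have $H_{d-1}\equiv I$ and $H_k\equiv0$ for all other $k\le2d-2$. So $\mathcal H$ is the block reversal modulo 2, and the system determines $F$.

We solve it by iterative refinement. To solve modulo 2, reverse the blocks of $R$. To solve modulo $2^{2t}$:

1. Find a solution $F'$ modulo $2^t$.
2. Form the residual $(R-\mathcal HF')/2^t$ modulo $2^t$.
3. Solve for the correction $F''$ modulo $2^t$, and return $F'+2^tF''$.

The residual needs one product of $m\times m$ polynomial matrices of degree $O(d)$ with $2t$-bit coefficients. By Kronecker substitution this costs $\tilde O(m^\omega dt)$. The whole solve therefore costs $\tilde O(m^\omega dP)$.

By (1), the series $(\sum_kH_kx^k)(I-\sum_jF_jx^{d-j})$ is, modulo $2^P$, a polynomial of degree less than $d$, which we can compute. Newton inversion of the second factor modulo $x^{4d}$ gives $H_k\bmod2^P$ for $k<4d$, at the same cost. These entries have modulus at most $2^{4d\beta}$, so we recover them exactly. The data for level $2d$ are submatrices of these $H_k$.

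At level $n$, the matrix $B$ is similar modulo $2^P$ to the companion matrix of $x^n-\sum_jF_jx^j$. The coefficients of its characteristic polynomial have modulus at most $2^{n\beta}$, so they too are recovered exactly. Each level costs $\tilde O((n/d)^\omega d^2p)\le\tilde O(n^\omega p)$. Finish with (F1). ∎

## 4. Averages over a circle

**Lemma 3.** Let $N'\le N$ be a power of two, and let $H(\zeta)=H_0+\zeta H_1+\zeta^{-1}H_1^*$ with $H_0$ Hermitian and $\|H_0\|,\|H_1\|\le2^p$. Suppose $H(\zeta)\succeq2^{-p}I$ whenever $\zeta^{N'}=1$. Then the mean of $H(\zeta)^{-1}$ over these $\zeta$ can be computed within $2^{-p}$ in $\tilde O(n^\omega p)\log N$ bit operations.

*Proof.* We use cyclic reduction. For $N'=1$ apply (F2). Otherwise $H_0=(H(1)+H(-1))/2\succeq2^{-p}I$. With $Z=\zeta H_1+\zeta^{-1}H_1^*$,
$$\tfrac12\big(H(\zeta)^{-1}+H(-\zeta)^{-1}\big)=(H_0-ZH_0^{-1}Z)^{-1}.$$
The matrix $H_0-ZH_0^{-1}Z$ has the same form in the variable $\zeta^2$, so $N'$ is halved. Being a harmonic mean, it obeys the same upper and lower bounds on the new grid.

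For grids with at least four points, the coefficients are Fourier coefficients of the grid values. Hence all coefficients, including those of the last two steps, have norm $2^{O(p)}$. An error $e$ in the coefficients at one step changes the grid values by at most $3e$ and the mean by at most $2^{O(p)}e$. These errors add, so $O(p)$ bits suffice. ∎

Say that the circle $(c,\rho)$ *$p$-separates* $A$ if:

* $\rho\ge2^{-p}$;
* $\sigma_{\min}(A-z)\ge2^{-p}$ for all $z\in\Omega(c,\rho)$;
* no eigenvalue $\lambda$ satisfies $|\ln(|\lambda-c|/\rho)|<10^{-6}n^{-2}$.

**Lemma 4.** Suppose $\|A\|=O(1)$ and $(c,\rho)$ $p$-separates $A$. The spectral projector $P$ for the eigenvalues inside the circle has norm $2^{O(p)}$. In $\tilde O(n^\omega p)\log N$ bit operations one can find $k=\operatorname{rank}P$ and approximate, within $2^{-p}$, a unitary matrix whose first $k$ columns span the range of $P$.

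*Proof.* Put $B=(A-c)/\rho$ and $h=10^{-6}n^{-2}$. The mean of $(I-\zeta B)^{-1}$ over $\zeta^N=1$ is $(I-B^N)^{-1}$, and it has norm $O(2^p)$. Lemma 3 computes it, because $-(I-\zeta B)^{-1}$ is the upper right block of $(G^*G)^{-1}$ for
$$G=\begin{pmatrix}I-\zeta B&I\\0&I\end{pmatrix}.$$

On the circles $|w|=e^{\pm h/2}$ we have
$$\|(w-B)^{-1}\|\le\|w-B\|^{n-1}/|\det(w-B)|\le2^{O(np)}.$$
The function $(1-w^N)^{-1}$ is within $O(e^{-Nh/2})$ of 1 on the inner circle and of 0 on the outer circle. Cauchy's formula gives
$$\|(I-B^N)^{-1}-P\|\le2^{O(np)}e^{-Nh/2}.$$
By the choice of $N$, this is below every tolerance $2^{-O(p)}$ that we need.

The nonzero singular values of a projector are at least 1. Hence $I-t(PP^*+t)^{-1}$ is within $t$ of the orthogonal projector $\Pi$ onto the range of $P$. By (F2) and (F3) we find a tridiagonal $T$ within $e=2^{-O(p)}$ of a unitary conjugate of $\Pi$.

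Then $|T_{i,i+1}T_{i+1,i+2}|\le\|T^2-T\|\le4e$. Deleting the off-diagonal entries of modulus at most $2\sqrt e$ leaves blocks of size at most 2, an observation going back to Bischof and Sun. Diagonalize these blocks and sort. The resulting unitary conjugates $\Pi$ to within $O(\sqrt e)$ of $\operatorname{diag}(I_k,0)$. It is therefore within $O(\sqrt e)$ of a unitary that does so exactly. ∎

## 5. Deterministic regularization on a grid

**Proposition 5.** There is a small integer $L$, independent of $p$, with the following property. Given $A$ of norm $O(1)$, a grid $\Omega$, and $\delta=2^{-p}$, one can compute $E$ with $\|E\|\le\delta$ and
$$\sigma_{\min}(A+E-z)\ge2^{-L}\delta\qquad(z\in\Omega).$$
The cost is $n^\omega p$ times a small factor.

We repeatedly reduce the total number of tiny singular values on the grid. The candidate perturbations come from a hierarchy of spaces of dimensions $2^q,2^{q-1},\dots,1$. Each is chosen to retain most of the near-null vectors, like a rank condenser [14].

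### 5.1 Selection

Put $\Delta=8nN$. Consider a list of families $(K_z)_{z\in\Omega}$, each of the form $K_z=[B-z,\,X]$ or $K_z=[(B-z)^*,\,X]$, where $X$ may be zero. Given $\tau$, we can *select* a family whose total $\sum_z\nu_{\tau/\Delta}(K_z)$ is at most the minimum of $\sum_z\nu_\tau(K_z)$ over the list.

To do so, let $t=\tau^2/\Delta$ and $f=\sum_z\operatorname{tr}\,t(K_zK_z^*+t)^{-1}$. Comparing term by term gives
$$\sum_z\nu_{\tau/\Delta}(K_z)-\tfrac18\le f\le\sum_z\nu_\tau(K_z)+\tfrac18.$$
Compute each $f$ within $1/8$ by Lemma 3 and take the smallest. The claim follows because the totals are integers.

### 5.2 Coarsening and smoothing

Let $w=2^j$ and $0<\varepsilon<1$. Following Ambainis and Smith [15], let $W$ range over the Hermitian Pauli matrices of size $w$ indexed by the multiset (F4) in $\mathbb F_2^{2j}$. For $w=1$ take $W=1$.

Conjugation by $W$ multiplies each Pauli matrix by a sign. For every non-identity Pauli matrix, this sign has mean at most $\varepsilon$ in modulus. Expanding in the Pauli basis gives, for Hermitian $B,C$,
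$$|\mathbb E\operatorname{tr}(BWCW)-\operatorname{tr}B\operatorname{tr}C/w|\le\varepsilon\|B\|_F\|C\|_F.$$
In particular, for $w\times a$ isometries $F,F'$,
$$\big|\,\mathbb E\|F^*WF'\|_F^2-a^2/w\,\big|\le\varepsilon a.\tag{2}$$

For $w\ge2$ and $W\ne I$, let $\Gamma_W$ be a $w\times(w/2)$ isometry with $\Gamma_W\Gamma_W^*=(I+W)/2$. It is explicit because $W$ is a monomial involution. For $W=I$, take any coordinate isometry of this size.

In the next two lemmas $M$ is $n\times n$, the matrices $X,Y$ are $n\times w$ of norm at most 1, and $0<\tau\le\delta$.

**Lemma 6 (coarsening).** If $w\ge2$ and $k=\nu_\delta(M)$, then
$$\mathbb E\,\nu_{\tau/5}([M,\delta X\Gamma_W])\le\nu_\tau([M,\delta X])+\min(k,\;4k^2/w+4\varepsilon k).$$

*Proof.* Let $\mathcal U$ be the left singular subspace of $M$ for singular values below $\delta$. Let $F$ be an orthonormal basis of $X^*\mathcal U$, and write $\Gamma=\Gamma_W$. Let $g$ count the eigenvalues of $F^*\Gamma\Gamma^*F$ below $1/4$.

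Then $g\le\min(k,4\|F^*WF\|_F^2)$. For $W\ne I$, each such eigenvalue gives an eigenvalue of $F^*WF$ below $-1/2$. For $W=I$ the bound is trivial.

Write $u=u_1+u_2$ with $u_1\in\mathcal U$ and $u_2\perp\mathcal U$, so that $\delta\|u_2\|\le\|M^*u\|$. By imposing $g$ linear conditions on $u$ we get $\|X^*u_1\|\le2\|\Gamma^*X^*u_1\|$, and hence
$$\delta\|X^*u\|\le2\delta\|\Gamma^*X^*u\|+3\|M^*u\|.$$
A further $\nu_\tau([M,\delta X])$ conditions give $\tau\|u\|\le\|[M,\delta X]^*u\|$. For such $u$,
$$\tau\|u\|\le4\|M^*u\|+2\delta\|\Gamma^*X^*u\|\le5\|[M,\delta X\Gamma]^*u\|.$$
Apply the min–max principle and (2). ∎

**Lemma 7 (smoothing).** Put
$$k'=\nu_{\tau/2}(M),\qquad e=\nu_\tau([M,\delta X])+\nu_\tau([M^*,\delta Y]),\qquad a=\max(k'-e,0).$$
Let $\sigma=\varepsilon(\tau/2\delta)^2$, $\eta=\sigma\tau/32$ and $\tau'=\sigma\eta/16$. Then
$$\nu_{\tau'}(M)+\mathbb E\,\nu_{\tau'}(M+\eta XWY^*)\le2k'-a^2/w+2\varepsilon a.$$

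*Proof.* Let $U,V$ be orthonormal bases of the left and right singular subspaces of $M$ for singular values below $\tau/2$. Put $E=\eta XWY^*$.

The range of $U$ has an $a$-dimensional subspace on which $\|[M,\delta X]^*u\|\ge\tau\|u\|$, and therefore $\|X^*u\|\ge(\tau/2\delta)\|u\|$. Let $F$ be an orthonormal basis of its image under $X^*$. Define $F'$ likewise from $V$ and $Y$.

Let $g$ count the singular values of $F^*WF'$ that are at least $\varepsilon$. Since $\|F^*WF'\|_F^2\le g+\varepsilon a$, inequality (2) gives $\mathbb Eg\ge a^2/w-2\varepsilon a$. Moreover $U^*EV$ has at least $g$ singular values that are at least $\eta\sigma$.

Let $\mathcal V_0,\mathcal V_1$ be the right singular subspaces of $M$ and $M+E$ for singular values below $\tau'$. For a unit $v\in\mathcal V_1$, write $v=v_1+v_2$ with $v_1=VV^*v$. From $\|Mv\|\le2\eta$ we get $\|v_2\|\le4\eta/\tau=\sigma/8$. So $v\mapsto v_1$ is injective on $\mathcal V_1$. Its image meets $\mathcal V_0$ in dimension at least $\dim\mathcal V_0+\dim\mathcal V_1-k'$.

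If $v_1\in\mathcal V_0$, then, since $U^*Mv_2=0$,
$$\|U^*Ev_1\|\le\|(M+E)v\|+\|Mv_1\|+\|Ev_2\|\le\eta\sigma/4<\eta\sigma\|v_1\|.$$
The intersection therefore has dimension at most $k'-g$. Hence $\dim\mathcal V_0+\dim\mathcal V_1\le2k'-g$. Take expectations. ∎

### 5.3 Proof of Proposition 5

Let $\ell=\lceil\sqrt q\rceil$. Let $\alpha=2^{-s}$ be the largest power of two that is at most $(32q)^{-\ell}/8$, and put $\varepsilon=\alpha^3$. Then $1/\varepsilon$ is small and $s\ell\ge q$.

We describe one round. Put $M_z=A-z$, $k_z=\nu_\delta(M_z)$ and $K=\sum_zk_z$.

1. Start with $X_0=Y_0=[I_n,0]$, of width $2^q$, and $\tau_0=\delta$.
2. For $i<q$, select $X_{i+1}$ among the matrices $X_i\Gamma_W$, using the families $[M_z,\delta X_i\Gamma_W]$ and threshold $\tau_i/5$. Select $Y_{i+1}$ in the same way using $M_z^*$. Put $\tau_{i+1}=\tau_i/(5\Delta)$.
3. Put $\tau=\tau_q$ and take $\eta,\tau'$ from Lemma 7. Select $E$ among $0$ and all $\eta X_iWY_i^*$ with $0\le i\le q$, using the families $M_z+E$ and threshold $\tau'$.

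We claim that
$$\sum_z\nu_{\tau'/\Delta}(M_z+E)\le(1-2\alpha^3)K.\tag{3}$$
This is clear if $K=0$, so assume $K>0$.

Let $w_i=2^{q-i}$, and let $\mu(i)$ be the sum of those $k_z$ that exceed $\alpha w_i$. Then $\mu$ is nondecreasing and $\mu(i)=K$ for $i\ge q$. Let $e_z(i)$ be the quantity $e$ of Lemma 7 for $M_z,X_i,Y_i$. It is zero for $i=0$. The losses in Lemma 6 at step $i$ sum to at most $\mu(i)+8\alpha K$, so
$$\sum_ze_z(i)\le2i\,(\mu(i)+8\alpha K).$$

Put $\beta_j=(32q)^{j-\ell}$, which is at least $8\alpha$ for $j\ge0$. Let $j\ge1$ be least with $\mu(js)\ge\beta_jK$. Then $j\le\ell$. Set $i=(j-1)s$. Either $i=0$, or $\mu(i)<\beta_{j-1}K$ and hence $i<q$. In both cases
$$\sum_ze_z(i)\le4q\beta_{j-1}K=\beta_jK/8.$$

Apply Lemma 7 at level $i$. The points with $k_z>\alpha^2w_i$ have total count $\mu(js)\ge\beta_jK$. At such a point,
$$a_z^2/w_i\ge\alpha^2a_z^2/k_z\ge\alpha^2(2k'_z-2e_z-k_z).$$
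Since $k'_z\le k_z$, this gives $2k'_z-a_z^2/w_i\le2k_z-\alpha^2(k_z-2e_z)$. At the other points, $2k'_z-a_z^2/w_i\le2k_z$. The sum over $z$ of the bounds in Lemma 7 is thus at most
$$2K-\tfrac34\alpha^2\beta_jK+2\varepsilon K\le(2-4\alpha^3)K.$$
So either $0$ or some $\eta X_iWY_i^*$ has total count at most $(1-2\alpha^3)K$ at threshold $\tau'$. Selection gives (3).

Now replace $A$ by $A+E$, rounded within $\tau'/(2\Delta)$, and replace $\delta$ by $\tau'/(2\Delta)$. Initially $K\le nN$, so the count is zero after $\lceil\alpha^{-3}\ln(2nN)\rceil$ rounds.

Each round changes $A$ by at most $\delta/16$ and at least halves $\delta$, so the total change is within the original tolerance. Each round adds $O(q\log\Delta+s)$ to $\log(1/\delta)$, so $L$ is small. The number of candidates examined is also small. ∎

## 6. Splitting the spectrum

**Proposition 8.** There is a small integer $Q\ge10$ with the following property. Given $\|A\|\le2$ and $\delta=2^{-p}\le1/4$, one can find one of the following, at a cost of $n^\omega p$ times a small factor.

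**(I)** A ball of matrices of radius $2^{-2Q}\delta$, all within $\delta$ of $A$, and a circle that $(p+2Q+3)$-separates every matrix in the ball. The number of eigenvalues inside the circle lies in $[n/30,29n/30]$.

**(II)** A scalar $z$ and an approximation, to any prescribed $O(p+Q)$ bits, of a unitary matrix whose first $k\ge n/(8Q)$ columns $Z$ satisfy $\|(A-z)Z\|\le\delta$.

Put $r_0=2^{-Q}\delta$ and $r_*=2^{-Q}r_0$. The algorithm maintains a shrinking ball of matrices, initially the ball of radius $r_0$ about $A$. A fact established for every matrix in the current ball remains true afterwards.

### 6.1 Freezing a circle

For a matrix $B$ with eigenvalues $\lambda_i$, define
$$J_B(c,\rho)=\sum_i\ln\max(|\lambda_i-c|,\rho).$$
If $\rho\le10$, $d\le1$, and every eigenvalue is at distance at least $d$ from $\Omega(c,\rho)$, then
$$\Big|\frac1N\sum_{z\in\Omega(c,\rho)}\ln|\det(B-z)|-J_B(c,\rho)\Big|\le\frac nN\ln\frac{40}d.\tag{4}$$
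To see this, put $w=(\lambda-c)/\rho$, so that $\prod_z|\lambda-z|=\rho^N|w^N-1|$. If $|w^N-1|\le1/2$, then $w$ is within $2|w^N-1|$ of an $N$th root of unity. Hence $|w^N-1|\ge d/20$. It follows that $|w^N-1|/\max(1,|w|^N)$ lies in $[d/40,2]$, which proves (4).

Let $L'=L+\lceil\log_2(16nN)\rceil$. To *freeze* a circle when the current ball has radius $r$:

1. Apply Proposition 5 to the centre with tolerance $r/2$, obtaining a matrix $A_1$.
2. Apply Proposition 2 to $A_1$ with tolerance $r_*/N$. This gives the new centre and its approximate eigenvalues.
3. Set the new radius to $r'=2^{-L'}r$.

We will freeze $O(\log(2n)\log^2\bar p)$ circles. Define $Q$ to be $L'$ times this bound, so the radius never falls below $r_*$.

Every $B$ in the new ball is within $2r'$ of $A_1$, so the new ball lies in the old one. At each grid point, the singular values of $B-z$ agree with those of $A_1-z$ up to factors $1\pm1/(4nN)$. Together with (4), this gives two facts on the new ball:
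$$\sigma_{\min}(B-z)\ge r_*\ \text{ on the grid},\qquad J_B(c,\rho)\text{ varies by at most }\xi=O(n\bar p/N).\tag{5}$$

### 6.2 Cutting near a circle

Given $c$ and $r_*/8\le\rho\le8$, the procedure $\mathrm{Cut}(c,\rho)$ finds a frozen circle with centre $c$ and radius in $[\rho,1.01\rho]$. This circle $(p+2Q+3)$-separates every matrix in the resulting ball.

Define the *tent count*
$$m_B(x,h)=\sum_i\Big(1-\frac{|\ln|\lambda_i-c|-x|}h\Big)_+=\frac{J_B(c,e^{x+h})-2J_B(c,e^x)+J_B(c,e^{x-h})}h.$$
Start with $h=1/300$ and $x=\ln\rho+h$. In one step, tile $[x-h/2,x+h/2]$ by eight tents of half-width $h/16$. Freeze the 17 circles given by their endpoints and midpoints. Then move to the tent with the least count, as computed from the eigenvalues of the centre. Perform $\lceil\log_4(4n)\rceil$ steps.

Throughout, $h>10^{-5}n^{-2}$. By the choice of $N$, the computed counts are accurate to $1/100$. By (5), each count varies over the ball by at most $4\xi/h\le1/100$.

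The eight small tents sum to at most twice the large one. So if the old count is at most $m$ throughout the old ball, the new count is at most $m/4+3/100$ throughout the new ball. Initially $m\le n$, so the final count is below $1/2$.

No matrix in the final ball therefore has an eigenvalue with $|\ln|\lambda-c|-x|\le h/2$. The circle $(c,e^x)$ is as required. By continuity, the number of eigenvalues inside it is constant on the ball, and we read it from the eigenvalues of the centre.

If this number ever lies in $[n/30,29n/30]$, we stop with outcome (I). Otherwise call the disc *light* if the number is below $n/30$, and *heavy* if it is above $29n/30$. By (5), a heavy disc has radius at least $r_*/2$.

### 6.3 The search

Start with the heavy disc $D_0$ given by $\mathrm{Cut}(0,3)$. Phase $t$ begins with a heavy disc $D_t=(c_t,\rho_t)$ and a ball with centre $A_t$.

1. Let $z_t$ be the coordinatewise median of the computed eigenvalues of $A_t$.
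2. Consider $\mathrm{Cut}(z_t,\rho)$ for $\rho=8,4,2,\dots,r_*/8$. The first is heavy and the last is light. By binary search, find two consecutive values that give a heavy and a light disc.
3. Take the smaller of this heavy disc and $D_t$, and call its radius $R$. Cover it by 25 discs of radius $R/3$, using a $5\times5$ grid, and apply Cut to each. They cannot all be light. Let $D_{t+1}$ be a heavy one.

A phase makes $O(\log\bar p)$ calls to Cut, and $\rho_{t+1}\le\rho_t/2$. Run $t_*=\lceil C_1\log\bar p\rceil$ phases, where $C_1$ is a large absolute constant. If outcome (I) has not occurred, let $A_*$ be the final centre and $D_*=(c_*,\rho_*)$ the final disc.

**Lemma 9.** In this case the mean of $\nu_{3r_0}(A_*-z)$ over $z\in\Omega(c_*,\rho_*)$ exceeds $n/Q$.

*Proof.* Suppose not. We first show that, for every $t$,
$$J_{A_t}(D_*)\le J_{A_*}(D_*)+O(n).\tag{6}$$
By comparing areas, choose a scalar $s$ with $|s|\le r_*$ such that the eigenvalues of $B=A_t+s$ are at distance at least $r_*/(2nN)$ from the grid. Since $\rho_*\ge r_*/2$, this shift changes $J(D_*)$ by at most $2n$.

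We have $\|B-A_*\|\le3r_0$. In passing from $A_*-z$ to $B-z$, a singular value that is at least $3r_0$ grows by at most a factor 2. By (5), any other grows by at most a factor $1+3r_0/r_*\le2^{Q+2}$. On average there are at most $n/Q$ of the latter kind. So the grid mean of $\ln|\det|$ grows by $O(n)$, and (4) gives (6).

Put $a_t=\ln(\rho_t/\rho_*)$ and
$$\varphi(\lambda)=\ln\frac{\max(|\lambda-c_*|,\rho_t)}{\max(|\lambda-c_*|,\rho_*)}\in[0,a_t].$$
The discs $D_t$ and $D_*$ are both heavy for $A_*$, so they meet and $|c_t-c_*|\le2\rho_t$. Thus $\max(|\lambda-c_t|,\rho_t)$ and $\max(|\lambda-c_*|,\rho_t)$ agree within a factor 3. For every matrix $B$,
$$J_B(D_t)-J_B(D_*)=\sum_i\varphi(\lambda_i(B))+O(n).$$
For $B=A_*$ the sum is at least $\frac{29}{30}na_t$. The circle of $D_t$ was frozen before phase $t$, so $J_{A_t}(D_t)\ge J_{A_*}(D_t)-\xi$. With (6), this gives
$$\sum_i\varphi(\lambda_i(A_t))\ge\tfrac{29}{30}na_t-Cn$$
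for an absolute constant $C$.

If $a_t\ge5C$, this exceeds $\frac34na_t$. Then more than half of the eigenvalues of $A_t$ have $\varphi>a_t/2$, so they lie within $\sqrt{\rho_t\rho_*}$ of $c_*$. Hence $|z_t-c_*|\le2\sqrt{\rho_t\rho_*}$.

Every disc about $z_t$ of radius at least $3\sqrt{\rho_t\rho_*}$ now contains $D_*$, and so is not light. Step 2 therefore finds a heavy disc of radius below $7\sqrt{\rho_t\rho_*}$, and $a_{t+1}\le a_t/2+2$.

If $a_t<5C$, then $a_{t+1}<5C$. In both cases $a_{t+1}\le a_t/2+O(1)$. Since $a_0=O(\bar p)$, we have $a_t=O(1)$ for $t\ge\log_2\bar p$. But $a_t\ge(t_*-t)\ln2$, which is a contradiction for large $C_1$. ∎

### 6.4 Outcome (II)

Put $\theta=(4r_0)^2$ and $f(z)=\operatorname{tr}\,\theta((A-z)^*(A-z)+\theta)^{-1}$. Since $\|A-A_*\|\le r_0$, Lemma 9 shows that $f$ has mean greater than $n/(2Q)$ on the final grid.

Split the grid into its two interleaved halves, estimate their means by Lemma 3, keep the larger, and repeat. This finds $z$ with $f(z)\ge n/(4Q)$. A singular value of $A-z$ that is at least $\delta/4$ contributes at most $256\cdot4^{-Q}\le1/(8Q)$. So at least $n/(8Q)$ singular values are below $\delta/4$.

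Let $H=(A-z)^*(A-z)$. By the Bauer–Fike theorem and continuity, the eigenvalues of any $H+E$ can be matched to those of $H$ within $2n\|E\|$. Proposition 2 therefore approximates the spectrum of $H$. Choose $\rho\in[\delta^2/4,\delta^2/2]$ at distance at least $\delta^2/(20n)$ from that spectrum. Lemma 4, applied to $H$ and the circle $(0,\rho)$, gives outcome (II).

The whole procedure makes a small number of calls to Propositions 2 and 5 and Lemmas 3 and 4, at precision $O(p+Q)$. This proves Proposition 8. ∎

## 7. Proof of Theorem 1

### Schur form

We define a recursive procedure with input $(A,\delta)$. It returns an upper triangular $T$ and a matrix $\tilde U$ such that, for some exactly unitary $U$,
$$\|\tilde U-U\|\le\delta,\qquad\|A-UTU^*\|\le\delta.\tag{7}$$
The case $n=1$ is trivial. Otherwise apply Proposition 8 with tolerance $\delta/8$, and put $r=2^{-2Q}\delta/8$ and $\delta'=r/16$.

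In outcome (I), let $A'$ be the centre of the ball and obtain a unitary $U_0$ from Lemma 4. In outcome (II), let $U_0$ be the unitary provided and put $A'=A-(A-z)ZZ^*$. In both cases $\|A-A'\|\le\delta/8$ and
$$U_0^*A'U_0=\begin{pmatrix}A_1&C\\0&A_2\end{pmatrix}.$$
Compute $U_0$ and these blocks within $\delta'$. Recurse on $A_2$, if it is nonempty, with tolerance $\delta'$, obtaining $U_2,T_2$.

In outcome (I), recurse on $A_1$ in the same way. In outcome (II) we have $A_1=zI$. Put $U_1=I$ and $\gamma=\delta/(100n)$. Let $T_1$ be diagonal, with entries within $\delta/8$ of $z$ and at distance at least $\gamma$ from each other and from the diagonal of $T_2$. Such entries can be chosen among $z+4\gamma j$ for $0\le j<n$.

Set $U=U_0\operatorname{diag}(U_1,U_2)$ and
$$T=\begin{pmatrix}T_1&\tilde C\\0&T_2\end{pmatrix},$$
where $\tilde C$ is the computed value of $U_1^*CU_2$, accurate to $10\delta'$. In outcome (I), $\|A'-UTU^*\|\le12\delta'<r$. In outcome (II) the bound is larger by at most $\delta/8$. This proves (7).

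At the top level, let $\delta$ be the largest power of two below $2^{-b}/(32nN)$. Then (7) gives part (a). The tolerances decrease geometrically, so all blocks have norm at most 2.

Block sizes shrink by a factor of at most $1-1/(8Q)$ per level, so the depth is $d=O(Q\log(2n))$. Each level adds $2Q+7$ bits of precision. All precisions are therefore $O(p_*)$, where $p_*=b+O(dQ)$ is $b$ plus a small quantity. Since $Q$ depends only polylogarithmically on $\bar p$, we have $p_*\le\bar p$ for large $C_0$, as assumed in §2.

The blocks at each depth have total size at most $n$. The total cost is thus $n^\omega b$ times a small factor.

### Conditioning of $T$

We show that the diagonal entries of $T$ are $2^{-O(p_*)}$-separated, and that its eigenprojectors have norm at most $\kappa=2^{O(dp_*)}$. Consider one node of the recursion, and let $P_1,P_2$ denote eigenprojectors of $T_1,T_2$.

In outcome (I), the segment from $A'$ to $UTU^*$ stays in the ball and is block triangular in the basis $U$. By continuity, the circle separates the spectrum of $T_1$ from that of $T_2$, with a gap of $2^{-O(p_*)}$. By Lemma 4, the corresponding spectral projector $P$ of $T$ has norm $2^{O(p_*)}$. The eigenprojectors of $T$ are $\operatorname{diag}(P_1,0)P$ and $(I-P)\operatorname{diag}(0,P_2)$.

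In outcome (II), the gap is at least $\gamma$ by construction. The eigenprojectors for the $i$th diagonal entry $\mu$ of $T_1$, and for an eigenvalue $\lambda$ of $T_2$, are
$$\begin{pmatrix}e_ie_i^*&e_ie_i^*\tilde C(\mu-T_2)^{-1}\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&(\lambda-T_1)^{-1}\tilde CP_2\\0&P_2\end{pmatrix}.$$
Here $\|(\mu-T_2)^{-1}\|\le n\max\|P_2\|/\gamma$ and $\|(\lambda-T_1)^{-1}\|\le1/\gamma$.

In both cases, the largest projector norm is at most $2^{O(p_*)}$ times the largest in the two children. The claim follows by induction on the depth.

### Eigenvectors

Let $\Lambda=\operatorname{diag}(\lambda_j)$ be the diagonal of $T$, and let $S$ be unit upper triangular with $TS=S\Lambda$. Column $j$ of $S$ and row $j$ of $S^{-1}$ are column $j$ and row $j$ of the $j$th eigenprojector. Hence $\|S\|,\|S^{-1}\|\le n\kappa$.

Compute a unit upper triangular $\tilde S$ by back substitution:
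$$\tilde S_{ij}=\operatorname{round}\Big(\frac{\sum_{k>i}T_{ik}\tilde S_{kj}}{\lambda_j-\lambda_i}\Big)\qquad(i<j).$$
The sums are exact, and the quotients are rounded to $p'=C_2dp_*$ bits for a large constant $C_2$.

Organize the rows recursively. Solve the lower half, add its contribution to the upper half by one matrix product, and solve the upper half. Row blocks of size $s$ cost $\tilde O((n/s)^2s^\omega p')$ in total, so the whole computation costs $\tilde O(n^\omega p')$.

The residual $R=T\tilde S-\tilde S\Lambda$ has entries of size $O(2^{-p'})$. Let $T_{<j}$ be the leading block of $T$ before index $j$. Above the diagonal, column $j$ of $\tilde S-S$ is $(T_{<j}-\lambda_j)^{-1}$ times column $j$ of $R$. Leading blocks of $S$ diagonalize leading blocks of $T$, so this inverse has norm at most $(n\kappa)^22^{O(p_*)}$.

For large $C_2$ we therefore have $\|\tilde S\|,\|\tilde S^{-1}\|\le2n\kappa$ and $\|T-\tilde S\Lambda\tilde S^{-1}\|\le\delta$. Return the exact product $V=\tilde U\tilde S$. By (7),
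$$\|A-V\Lambda V^{-1}\|\le10\delta\le2^{-b},\qquad\log(\|V\|\|V^{-1}\|)=O(dp_*).$$
This proves part (b). ∎

## 8. Two remarks

**Optimality.** Let $\|X\|,\|Y\|\le1$, and let $D$ be diagonal with equally spaced entries $d_j\in[1/4,1/2]$. For $\epsilon\ll1/n$, the Hermitian matrix
$$\begin{pmatrix}D&\epsilon Y^*&0\\\epsilon Y&0&\epsilon X^*\\0&\epsilon X&0\end{pmatrix}$$
has a simple eigenvalue near $d_j$, with gap $\Omega(1/n)$. Scale its eigenvector so that coordinate $j$ is 1. The third block is then $\epsilon^2d_j^{-2}XYe_j+O(n\epsilon^3)$. So one Schur form with $O(b+\log n)$ bits gives $XY$ to $b$ bits, after $\tilde O(n^2b)$ further operations.

**Polynomial conditioning.** Suppose $A$ has an eigenvector matrix of condition number $K$ and eigenvalue gap $g$, and that $2^{-b}\le g/(4K)$. Integrating the resolvent over circles of radius $g/2$ shows that the eigenprojectors of $T$ have norm at most $2K$. Our $V$ then has condition number $O(n^2K^2)$.

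By [1], a Gaussian perturbation of size $\delta$ makes $K$ and $1/g$ polynomial in $n/\delta$ with high probability. One such perturbation before running the algorithm therefore gives a polynomially conditioned $V$ in the same time. We do not know how to obtain that bound on $V$ deterministically in this time.

## References

1. J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. *Found. Comput. Math.* 23 (2023). arXiv:1912.08805.
2. N. Amsel et al. Linear systems and eigenvalue problems: open questions from a Simons workshop. arXiv:2602.05394.
3. M. J. Colbrook. Schur decomposition with logarithmic precision in cubic time up to logarithmic factors. arXiv:2611.29923.
4. M. J. Colbrook. Deterministic regularisation of the nonsymmetric eigenproblem. arXiv:2611.28614.
5. V. Y. Pan, Z. Q. Chen. The complexity of the matrix eigenproblem. STOC 1999.
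6. R. Shah. Fast Hermitian diagonalization with nearly optimal precision. arXiv:2408.09880.
7. A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. ICALP 2025. arXiv:2410.21550.
8. R. Tamstorf, J. Benzaken, S. F. McCormick. Discretization-error-accurate mixed-precision multigrid solvers. arXiv:2007.06628.
9. G. Villard. On computing the determinant over a ring. arXiv:2611.07786.
10. J. D. Dixon. Exact solution of linear equations using $p$-adic expansions. *Numer. Math.* 40 (1982).
11. V. Y. Pan. Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding. *J. Symbolic Comput.* 33 (2002).
12. J. Demmel, I. Dumitriu, O. Holtz. Fast linear algebra is stable. *Numer. Math.* 108 (2007).
13. N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures Algorithms* 3 (1992).
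14. M. A. Forbes, V. Guruswami. Dimension expanders via rank condensers. arXiv:1411.7455.
15. A. Ambainis, A. Smith. Small pseudo-random families of matrices: derandomizing approximate quantum encryption. arXiv:quant-ph/0404075.
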